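\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}

\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\newtheorem{rem}[prop]{Remark}

\def\co{\colon\thinspace}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\rmd}{\mathrm{d}}
\newcommand{\rme}{\mathrm{e}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\tSigma}{\widetilde{\Sigma}}

\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\arsinh}{arsinh}
\DeclareMathOperator{\II}{II}

\begin{document}

\title[Quotients of Hadamard manifolds]{Smooth manifolds as quotients\\
of Hadamard manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}


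\begin{abstract}
We show that every closed smooth manifold is the quotient of a closed
Riemannian manifold of non-positive sectional curvature by a finite abelian
group of isometries. The curvature can be made equal to $-1$ off a set of
arbitrarily small relative volume. This settles, in all dimensions, the
non-positively curved version of a question of Gromov on hyperbolic orbifolds.
\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Introduction}
A \emph{normal crossing cover} of a smooth $n$-manifold $M$ consists of a
smooth manifold $N$, an effective action of a finite group $G$ on~$N$, and a
smooth map $\pi\co N\rightarrow M$, subject to two conditions:
\begin{itemize}
\item[(i)] $\pi$ induces a homeomorphism $N/G\rightarrow M$.
\item[(ii)] In suitable local coordinates on $N$ and $M$, with values in
$\R^{n-2j}\times\C^j$, we have
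$\pi(x,z_1,\ldots,z_j)=(x,z_1^2,\ldots,z_j^2)$.
\end{itemize}
A $G$-invariant metric on $N$ then turns $M$ into the underlying space of a
Riemannian orbifold. The model case is that of a hyperelliptic surface lying
over the $2$-sphere, which shows that $N$ may be hyperbolic even when $M$ is
simply connected.

Gromov~\cite{grom14} has asked whether every closed smooth $n$-manifold is
PL homeomorphic to a quotient of hyperbolic space $\HH^n$ by a discrete group
of isometries. For surfaces this is elementary, and for orientable
$3$-manifolds it is a theorem of Hilden, Lozano, Montesinos and
Whitten~\cite{hlmw87}. Panov and Petrunin~\cite{pape12} realised every
finitely presented group as the fundamental group of a compact quotient of
$\HH^3$ or~$\HH^4$. They also point out that a positive answer for $S^n$
requires a cocompact lattice generated by rotations, and that Vinberg's
theorem on reflection groups~\cite{vinb85} speaks against the existence of
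such lattices for large~$n$; see \cite[Section~2]{pape12}.

This raises the problem whether the sign of the curvature alone restricts the
quotient. In other words, one replaces $\HH^n$ by an arbitrary
\emph{Hadamard manifold}, i.e.\ a complete, simply connected Riemannian
manifold of sectional curvature $\sec\leq 0$. Our main theorem says that there
is no restriction at all, even if one insists on the metric being hyperbolic
on all but a small part of the volume.

\begin{thm}
\label{thm:main}
Let $M$ be a closed, connected smooth manifold of dimension $n\geq 2$, and let
$\varepsilon>0$. Then $M$ has a connected normal crossing cover $N$ with group
$G=(\Z/2)^k$, $k\leq n$, carrying a $G$-invariant smooth Riemannian metric
such that
\begin{itemize}
\item[(a)] $\sec\leq 0$ everywhere;
\item[(b)] $\sec\equiv-1$ on an open set of volume at least
$(1-\varepsilon)\vol(N)$.
\end{itemize}
\end{thm}

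Lifting the action to the universal cover of~$N$, we obtain $M$ as the
quotient of a Hadamard manifold by a discrete cocompact group of isometries.
In particular, $M$ is the orbit space of a smooth, properly discontinuous
action on~$\R^n$. No orientability is assumed, and the covering map is smooth
for the given differentiable structure on~$M$.

\begin{rem}
Theorem~\ref{thm:main} does not decide Gromov's question in constant
curvature, nor its analogue for $\sec<0$. The metrics we construct contain
open sets that split as Riemannian products.
\end{rem}

The closest earlier results valid in all dimensions come from hyperbolisation.
The procedures of Gromov, Davis--Januszkiewicz and Charney--Davis
\cite{grom87,daja91,chda95} produce singular metrics, and such metrics cannot
in general be smoothed~\cite{djl12}. Ontaneda~\cite{onta20} succeeded in
smoothing a suitable strict hyperbolisation. He obtains, for any~$M$, a closed
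manifold of pinched negative curvature and a map to $M$ that is surjective on
homology. His curvature bounds are stronger than ours. On the other hand, his
map collapses topologically complicated pieces onto cells, and it does not
exhibit $M$ as an orbit space. Metrics with $\sec\leq 0$ on branched covers
are constructed in \cite{grth87,clmm26}, but there the base is non-positively
curved to begin with.

The proof of Theorem~\ref{thm:main} takes place one dimension higher: we
realise $M$ as the boundary of a non-positively curved manifold with corners.
That this suffices is the content of the following proposition. It is proved
in Section~\ref{section:corners}, where the terminology is explained.

\begin{prop}
\label{prop:corners}
Let $P$ be an $(n+1)$-dimensional manifold with $n+1$ walls, carrying an obtuse
polyhedral metric with $\sec\leq 0$. Then the rounded boundary of $P$ has a
normal crossing cover with group $(\Z/2)^n$ and an invariant metric with
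$\sec\leq 0$.
\end{prop}

To find $P$, we smooth a hyperbolic cone over a triangulation of $M$ and cut it
off along a very large hyperbolic polytope. Compact right-angled polytopes
do not exist in $\HH^d$ for $d\geq 5$. The substitute we use is described, in
the Klein model, by the next theorem. Write $W_d$ for the group of signed
permutations of the coordinates of~$\R^d$.

\begin{thm}
\label{thm:polytope}
For all $d\geq 1$ and $\Lambda>0$ there is a $W_d$-invariant convex
$d$-dimensional polytope $\Omega$ in the open unit ball of $\R^d$ with these
properties:
\begin{itemize}
\item[(i)] For each proper face $f$, the point $c_f$ of the affine hull of $f$
closest to the origin lies in the relative interior of~$f$.
\item[(ii)] On each facet not parallel to the $x_i$-axis we have
$x_i^2>\Lambda^2(1-|x|^2)$.
\end{itemize}
\end{thm}

Polytopes with property (i) are known as \emph{perfectly centred},
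see~\cite{fuwe07}. This property will give us obtuse corners. Property (ii)
says that each facet is either orthogonal to a given coordinate hyperplane or
at a large hyperbolic distance from it, which leaves room for smoothing the
cone.

Theorem~\ref{thm:polytope} is proved in Section~\ref{section:polytopes}. In
Section~\ref{section:cone} we build $P$ and deduce Theorem~\ref{thm:main},
apart from statement~(b), which is the subject of
Section~\ref{section:volume}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Corners and branched covers}
\label{section:corners}
This section contains the proof of Proposition~\ref{prop:corners}. We first
turn obtuse corners into right-angled ones. Then we remove the corners, two
walls at a time, each time passing to a double branched cover.

\subsection{Manifolds with walls}
By a \emph{manifold with walls} we mean a smooth manifold with corners $P$, not
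necessarily compact, whose boundary is the union of finitely many compact
hypersurfaces with corners, the \emph{walls}. These may be disconnected, but a
corner point of codimension $j$ has to lie on exactly $j$ of them.

Choose a vector field near $\partial P$ that points outwards across every wall.
Its flow lines near $\partial P$ form a closed smooth manifold, the
\emph{rounded boundary} of~$P$. This may be identified with any transverse
hypersurface meeting each of these flow lines once. The vector fields in
question form a convex set, so the diffeomorphism type does not depend on the
choice.

\begin{defn}
A Riemannian metric on $P$ is \emph{polyhedral} if each wall $F$ has a defining
function $s_F\geq 0$, given near $F$, whose gradient is a parallel unit vector
field. For $x\in\partial P$, let $\Gamma_x$ be the Gram matrix of the vectors
$\nabla s_F$ with $x\in F$. The metric is \emph{obtuse} if the off-diagonal
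entries of each $\Gamma_x^{-1}$ are non-positive, and \emph{right-angled} if
each $\Gamma_x$ is the unit matrix.
\end{defn}

In a right-angled metric, an intersection $C$ of $j$ walls has a neighbourhood
isometric to $C\times[0,\gamma)^j$ for some $\gamma>0$.

\subsection{From obtuse to right angles}

\begin{lem}
\label{lem:right}
If $P$ carries an obtuse polyhedral metric with $\sec\leq 0$, there is a
manifold $\widehat{P}$, with the same number of walls and the same rounded
boundary, that carries a right-angled metric with $\sec\leq 0$.
\end{lem}

\begin{proof}
Let $\gamma>0$ be small, and extend each $s_F$ to all of $P$ such that it is
larger than $2\gamma$ away from a collar of~$F$. Let $c\subset\R^2$ be a smooth
convex curve made up of the vertical segment $\{0\}\times[\gamma,2\gamma]$ and
the graph of a function $\chi\co(0,\infty)\rightarrow[0,\gamma)$ with
$\chi'\leq 0$, $\chi''\geq 0$, and $\chi=0$ on $[\gamma,\infty)$. With one
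new real coordinate $h_F$ for each wall, set
\[ \widehat{P}:=\bigl\{(x,(h_F))\co (s_F(x),h_F)\in c\;\text{ for all $F$}
\bigr\}.\]
The $\rmd s_F$ with $s_F\leq 2\gamma$ are linearly independent, so
$\widehat{P}$ is a manifold with walls $\{h_F=2\gamma\}$. Both $P$ and
$\widehat{P}$ have the same rounded boundary as their common part
$\bigcap_F\{s_F\geq\gamma\}$. Give $\widehat{P}$ the metric induced by the
product of $P$ with Euclidean space. Near the wall $\{h_F=2\gamma\}$ the
parallel field $\partial_{h_F}$ is tangent to~$\widehat{P}$, so this metric is
right-angled.

Over the interior of $P$, the manifold $\widehat{P}$ is the graph of the
functions $\chi(s_F)$, where we need only consider the walls with
$s_F\leq\gamma$. Let $\Gamma$ be the Gram matrix of their gradients, and
$\Psi$ the diagonal matrix with entries $\chi'(s_F)$. The normal vectors
$\partial_{h_F}-\chi'(s_F)\nabla s_F$ have Gram matrix $A=I+\Psi\Gamma\Psi$,
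and the second fundamental form pairs with them to give
$\chi''(s_F)\,\rmd s_F^2$. By the Gau{\ss} equation, $\Rm(v,w,w,v)$ for
$\widehat{P}$ equals the corresponding term for $P$ plus
\[ \sum_{F<F'}(A^{-1})_{FF'}\,\chi''(s_F)\,\chi''(s_{F'})\,
\bigl((\rmd s_F\wedge\rmd s_{F'})(v,w)\bigr)^2.\]
Now $A^{-1}=I-\Psi(\Gamma^{-1}+\Psi^2)^{-1}\Psi$. The matrix
$\Gamma^{-1}+\Psi^2$ is positive definite with non-positive off-diagonal
entries, so the Neumann series shows that its inverse has non-negative entries.
Hence $(A^{-1})_{FF'}\leq 0$ for $F\neq F'$, and $\sec\leq 0$ on the closure of
the graph. Every other point of $\widehat{P}$ is joined to that closure by flow
lines of the parallel fields~$\partial_{h_F}$, so $\sec\leq 0$ holds there too.
\end{proof}

\subsection{A double cover of the rounded quadrant}
Let $\Sigma$ be the quadrant $[0,\infty)^2$ with its corner rounded off by a
convex curve inside the square $[0,\gamma)^2$.

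\begin{lem}
\label{lem:pocket}
There is a double cover $\tSigma\rightarrow\Sigma$, branched at two interior
points, with an invariant metric of non-positive curvature that is a product
near $\partial\tSigma$. Outside the square, the cover is trivial and a local
isometry.
\end{lem}

\begin{proof}
By scaling, we may take $\gamma$ to be large. Remove $[0,1)^2$ from the
quadrant, and glue the two new edges to each other. This gives a flat surface
with geodesic boundary and a cone point of angle $3\pi/2$ at $(1,1)$. Slit it
open from $(1,1)$ to $(2,2)$, and sew into the slit a pocket made of two equal
rectangles glued along three sides. The ends of the slit now have angles
$5\pi/2$ and $3\pi$, and the two corners of the pocket have angle~$\pi$.

The double cover branched at these two corners is smooth at the branch points,
and its four cone points have angles $2\pi\beta$ with $\beta>1$. Near each of
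them we substitute, equivariantly, a metric $\rmd r^2+f(r)^2\,\rmd\theta^2$
with $f$ convex, $f(r)=r$ near $r=0$, and $f'=\beta$ outside a small interval.
The quotient of the resulting surface, with the chart $z^2$ at the branch
points, differs from the quadrant only inside a disc, so it can be identified
with~$\Sigma$ as claimed.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:corners}}
By Lemma~\ref{lem:right} we may assume that $P$ is right-angled. For
$j=0,\ldots,n$ we construct a right-angled manifold $P_j$ with $n+1-j$ walls
and $\sec\leq 0$, and a normal crossing cover $P_j\rightarrow P_j'$ whose group
$(\Z/2)^j$ acts by isometries preserving each wall. The manifold $P_j'$ will
have the same rounded boundary as $P$, and the product structures near the
walls of $P_j$ will descend to smooth product structures on~$P_j'$.

Start with $P_0=P_0'=P$. Given $P_j$, let $C$ be the intersection of two of its
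walls, and $C'$ its image in~$P_j'$. Near $C$ and~$C'$, the two manifolds are
products with a neighbourhood of the corner of a quadrant. For small~$\gamma$,
define $P_{j+1}'$ by replacing this quadrant with~$\Sigma$. Define $P_{j+1}$ by
taking two copies of $P_j$ and replacing the two quadrants with~$\tSigma$.
The two chosen walls are thereby merged into one. Any other wall $F$ continues
as $(C\cap F)\times\tSigma$, so the metric remains right-angled. The new piece
$C\times\tSigma$ has $\sec\leq 0$, and the map
$C\times\tSigma\rightarrow C'\times\Sigma$ is a product of normal crossing
covers. This completes the inductive step.

The boundary of $P_n$ is smooth and totally geodesic, and
$\partial P_n\rightarrow\partial P_n'$ is the cover we were looking for.\qed

\begin{rem}
\label{rem:small}
Lemma~\ref{lem:right} and each of the inductive steps alter the boundary only
within distance $O(\gamma)$ of the corners, and the new part of the boundary
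has volume~$O(\gamma)$. So we can arrange that $\vol(\partial P_n')$ is as
close as we wish to $\vol(\partial P)$, and that a given compact subset of
$\partial P$ disjoint from the corners survives, with its metric, in the
unbranched part of~$\partial P_n'$.
\end{rem}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Perfectly centred polytopes}
\label{section:polytopes}
The polytope of Theorem~\ref{thm:polytope} will be the central tile in a
subdivision of a cube, constructed by induction on the dimension. The number
$\Lambda$ is fixed throughout this section.

\subsection{Mosaics}
A \emph{mosaic} on a cube in $\R^m$, or on $\R^m$ itself, is a locally finite
face-to-face subdivision into convex polytopes, together with a continuous
function $D$ such that $D+|x|^2$ is affine on each cell. The $m$-dimensional
cells are called \emph{tiles}. On a cell $\sigma$ we can write
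$D=\mathrm{const}-|x-c_{\sigma}|^2$ for a unique point $c_{\sigma}$ in the
affine hull of~$\sigma$, its \emph{centre}. The mosaic is \emph{centred} if
$c_{\sigma}\in\sigma$ for all cells, and \emph{strictly centred} if each
$c_{\sigma}$ lies in the relative interior of~$\sigma$.

On a tile $\sigma$, the gradient of $D+|x|^2$ is~$2c_{\sigma}$. Comparing
adjacent tiles, we see that this function is convex if the mosaic is centred.

\begin{defn}
A mosaic $D$ on $[-a,a]^m$ is \emph{wide} if it is $W_m$-invariant, if
$0<\Lambda^2D<a^2$, and if $x_i^2>\Lambda^2D(x)$ on every tile whose centre has
non-zero $i^{\mathrm{th}}$ coordinate.
\end{defn}

\begin{lem}
\label{lem:strict}
If $[-A,A]^m$ has a wide centred mosaic~$D$, then a slightly larger cube has a
wide, strictly centred mosaic.
\end{lem}

\begin{proof}
Extend $D$ to $\R^m$ by reflections in the facets of the cube. Triangulate the
cells in order of increasing dimension, by coning from $c_{\sigma}$ over the
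facets of $\sigma$ not containing~$c_{\sigma}$. This is consistent, because any
face of $\sigma$ that contains $c_{\sigma}$ has the same centre as~$\sigma$.
Every edge $vv'$ of the triangulation satisfies
\[ |v-v'|^2=|D(v)-D(v')|.\]
So the vertices $v_0,\ldots,v_k$ of a simplex can be ordered such that $D$ is
strictly decreasing, and then the vectors $v_j-v_{j-1}$ are pairwise
orthogonal. In particular, a symmetry of $D$ that preserves a simplex fixes its
vertices.

For small $\kappa>0$ let $\psi(t)=t+\kappa\rme^{-t}$, and set
\begin{equation}
\label{eqn:max}
E(x):=\max_v\bigl(\psi(D(v))-|x-v|^2\bigr),
\end{equation}
where $v$ runs over the vertices of the triangulation. For a simplex $\tau$,
let $o_{\tau}$ be the point in its affine hull at which the terms of its
vertices agree. One computes
\[ o_{\tau}=v_0+\sum_{j=1}^k\theta_j(v_j-v_{j-1}),\qquad
2\theta_j-1=\frac{\psi(D(v_{j-1}))-\psi(D(v_j))}{D(v_{j-1})-D(v_j)}.\]
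Since $\psi$ is strictly convex with $0<\psi'<1$ on $(0,\infty)$, we have
$1>\theta_1>\ldots>\theta_k>0$. Thus $o_{\tau}$ lies in the relative interior
of~$\tau$.

The piecewise affine function with values $|v|^2-\psi(D(v))$ at the vertices has
gradient $2o_{\tau}$ on each $m$-simplex~$\tau$. It is therefore convex, with
these simplices as its domains of linearity, and $E$ is a mosaic whose cells
$\tau^*$ are dual to the simplices~$\tau$. The centre of $\tau^*$
is~$o_{\tau}$. If $\tau$ and a further vertex $v$ span a simplex, then
$o_{\tau\cup v}-o_{\tau}$ is orthogonal to $\tau$ and points to the side
of~$v$. So at $o_{\tau}$ the term of $v$ is strictly smaller than those
of~$\tau$. By convexity, the maximum in (\ref{eqn:max}) at $o_{\tau}$ is
attained by the vertices of $\tau$ and by no others. This says that $E$ is
strictly centred.

In particular, $E(v)=\psi(D(v))$ for each vertex. The limit $E_0$ of $E$ for
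$\kappa\rightarrow 0$ therefore agrees with $D$ at the vertices, and the
convexity of $E_0+|x|^2$ gives $E_0\leq D$. As the centres of the tiles of $D$
are vertices, $E_0=D$. If the term of $v$ is maximal at $x$ for $\kappa=0$,
then $2v$ is a subgradient of $D+|x|^2$ at~$x$, so $v$ is a convex combination
of centres of tiles containing~$x$. For $x\in[-A,A]^m$ and $v_i\neq 0$, this
forces $x_i^2>\Lambda^2D(x)$. By compactness, the restriction of $E$ to
$[-A-\delta,A+\delta]^m$ is wide for all sufficiently small $\kappa$
and~$\delta$.

Finally, at a point of a hyperplane $\{x_i=\pm A\}$, the maximising vertices
form a simplex preserved by the reflection, so they lie in that hyperplane. The
same is then true at nearby points. Hence, for $\kappa$ fixed and $\delta$
small, the centre of the intersection of $\tau^*$ with a face of the larger
cube is found by changing some coordinates of $o_{\tau}\in[-A,A]^m$ from
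$\pm A$ to $\pm(A+\delta)$. This point is still in the relative interior, so
the restriction is strictly centred.
\end{proof}

\subsection{Inserting a central tile}
The idea in the next lemma is to use a grid whose coordinates form a geometric
progression. The diagonal of each box then points at the origin.

\begin{lem}
\label{lem:step}
Let $m\geq 1$, and let $E$ be a wide, strictly centred mosaic on
$[-a,a]^{m-1}$. Then some cube in $\R^m$ has a wide centred mosaic with a tile
$\Omega_0$ of centre $0$ in the interior of the cube, such that each face of
$\Omega_0$ contains its centre in its relative interior.
\end{lem}

\begin{proof}
Put a copy of $E$ on each facet of $[-a,a]^m$; by symmetry, these copies fit
together. Write $\bar{x}$ for the point of this cube nearest to~$x$, and
outside the open cube set
\[ e(x):=E(\bar{x})+|\bar{x}|^2,\qquad C:=\max e.\]
The construction depends on a large number $R$, and all limits below refer
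to $R\rightarrow\infty$.

Let $t_j=a(1+R^{-3})^j$, $j\geq 0$, and let $A$ be the first $t_j$ exceeding
$(\Lambda+2)R$. Let $\ell$ be the continuous function that vanishes on $[0,a]$
and has slope $2t_j$ on $[t_{j-1},t_j]$. Set
\[ L(x):=\sum_{i=1}^m\ell(|x_i|),\qquad Q:=\{L\leq R^2\}.\]
Then $Q$ is a convex polytope, and
$0\leq L+|\bar{x}|^2-|x|^2\leq R^{-3}|x|^2$. Let $h$ be the positively
homogeneous function of degree one that equals $2R^2-2C+e$ on~$\partial Q$.
Define a continuous function $D$ on $[-A,A]^m$ by
\[ D+|x|^2:=\begin{cases}
e+L                           & \text{outside $Q$},\\
\max\{h-R^2+2C,\,R^2-4C\}     & \text{on $Q$}.
\end{cases}\]
The central tile will be $\Omega_0:=\{h\leq 2R^2-6C\}$, where
$D=R^2-4C-|x|^2$.

\emph{Cells outside $Q$.} Up to symmetry, these are the sets
$(\tau\times\beta)\cap\{L\geq R^2\}$. Here $J$ is a proper subset of
$\{1,\ldots,m\}$, the factor $\tau\subset\R^J$ is a cell of $E$ in the face
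$\{x_i=a\text{ for }i\notin J\}$, and $\beta\subset\R^{J^c}$ is a product of
points $t_j$ and intervals $[t_{j-1},t_j]$. The centre of $\tau\times\beta$ is
$(c_{\tau},v)$, where $v$ is the outermost corner of~$\beta$. Since $L$ is
maximal there, the truncated cell contains its centre. Moreover,
$D(x)-E(\bar{x})\rightarrow 0$ uniformly outside~$Q$.

\emph{Cells in $\partial Q$.} These are the sets $\tau\times\varphi$ with
$\varphi=\beta\cap\{L=R^2\}$. We claim that the point $z_{\varphi}$ of the
affine hull of $\varphi$ closest to the origin lies in the relative interior
of~$\varphi$. We may assume that $\varphi$ is not a point, so that it separates
the innermost from the outermost corner of~$\beta$. Consider the coordinates
that vary on~$\beta$. In these, the gradient of $L$ is~$2v$, so $z_{\varphi}$
is proportional to~$v$. The same holds for the innermost corner, since all the
ratios $t_j/t_{j-1}$ are equal. Thus $z_{\varphi}$ lies on the open diagonal
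of~$\beta$, which proves the claim. The centre of $\tau\times\varphi$ is
$(c_{\tau},z_{\varphi})$.

\emph{Cells between $\partial\Omega_0$ and $\partial Q$.} The function $h$ is
linear on the cone over $\tau\times\varphi$. We take as cells the frustum
\[ \bigl\{s\cdot(y,z)\co (y,z)\in\tau\times\varphi,\ s_0(y)\leq s\leq 1\bigr\},
\qquad s_0:=\frac{2R^2-6C}{2R^2-2C+e},\]
and its inner face $\{s=s_0\}$. Here $e=e(y,z)$ depends on $y$ only. On the
frustum,
\[ D=s\,(2R^2-2C+e)-R^2+2C-s^2\bigl(|y|^2+|z|^2\bigr).\]
Since $|y|^2+|z|^2=R^2+e-E(y)+o(1)$, we find
\[ \bigl|\partial_sD-2R^2(1-s)+2C\bigr|\leq C+o(1),\qquad
2R^2(1-s_0)=4C+e+o(1).\]
So $\partial_sD$ is bounded, positive at $s=s_0$, and negative at $s=1$, and
$D-E(y)\rightarrow 0$ uniformly. Consider the point where $D$ is maximal on the
frustum, or on its inner face. It has $z=z_{\varphi}$. Its $y$-coordinate tends
to~$c_{\tau}$, and hence lies in the relative interior of $\tau$ for large~$R$,
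there being only finitely many~$\tau$. For the frustum we also have $s_0<s<1$.
Thus the maximum is attained in the relative interior of the cell, at its
centre.

It follows that $h$ is strictly convex across the boundary between any two
adjacent $m$-dimensional cones. So $\Omega_0$ is a convex polytope whose proper
faces are the inner faces, and $D$ is a centred mosaic.

\emph{Wideness.} Outside $\Omega_0$ we have $D(x)-E(\bar{x})\rightarrow 0$
uniformly. Together with the concavity of $D$ on $\Omega_0$, this gives
$0<D<R^2<A^2/\Lambda^2$. A tile other than $\Omega_0$ belongs to a cell $\tau$
of full dimension in~$\R^J$. Its centre has the same $J$-coordinates as
$c_{\tau}$, and so does the centre of any tile of $E$ containing~$\tau$.
Suppose that the $i^{\mathrm{th}}$ coordinate of the centre is non-zero. If
$i\in J$, then $y_i^2>\Lambda^2E(y)$ on~$\tau$. If $i\notin J$, then
$|x_i|\geq a-o(1)$ on the tile, and $a^2>\Lambda^2E$. In either case
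$x_i^2>\Lambda^2D$ on the tile, once $R$ is large.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:polytope}}
Begin in dimension zero with $E=1$ and $a>\Lambda$, and apply
Lemmas~\ref{lem:step} and~\ref{lem:strict} alternately. We arrive at a tile
$\Omega_0\subset\R^d$ on which $D=w-|x|^2>0$ for some constant~$w$. Set
$\Omega:=\Omega_0/\sqrt{w}$. Property (i) is part of Lemma~\ref{lem:step}.
The normal to a facet of $\Omega_0$ is proportional to the centre of the
adjacent tile, so property (ii) follows from wideness.\qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Convex hypersurfaces over a cone}
\label{section:cone}
From now on $d=n+1$. The cone over a triangulation of $M$ is a union of
orthants $[0,\infty)^d$. We smooth its flat metric within bounded distance of
the singular set. We then describe a convex hypersurface in Minkowski space
$\R^{d,1}$ that can be transplanted to the product of the smoothed cone with a
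time axis.

\subsection{Dual cells}
Fix a smooth triangulation $K$ of~$M$. We regard simplices as non-empty sets of
vertices. The following is the usual dual cell decomposition; we include the
argument in order to keep track of the smooth structure.

\begin{lem}
\label{lem:dual}
There is a $d$-dimensional manifold $X$ with rounded boundary $M$ and one wall
$X_v$ for each vertex of~$K$, such that $X_{\sigma}:=\bigcap_{v\in\sigma}X_v$
is empty for $\sigma\notin K$, and for $\sigma\in K$ becomes a smooth disc of
dimension $d-|\sigma|$ when its corners are rounded.
\end{lem}

\begin{proof}
Extend the barycentric coordinates to homogeneous, piecewise smooth functions
$t_v$ on $M\times(0,\infty)$. The coordinate field $\partial_v$ is continuous
on $\{t_v>0\}$, and $t_v\partial_v$ extends continuously by zero. Mollify $t_v$
to a smooth function $\tilde{t}_v$. The derivatives of $\tilde{t}_v$ along
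these continuous fields approximate those of $t_v$ uniformly on compact sets.
Hence $X:=\bigcap_v\{\tilde{t}_v\leq 1\}$ is a manifold with walls, across
which the radial field $\sum t_v\partial_v$ points outwards. So its rounded
boundary is~$M$.

The manifold $X_{\sigma}$ meets the cone over $\sigma$ transversely in a single
point. Adding small multiples of the $\partial_v$, $v\in\sigma$, to
$\sum_{v\notin\sigma}t_v\partial_v$, we obtain a continuous field $Y$ tangent
to~$X_{\sigma}$ and pointing outwards along its boundary. The function
$\mu=\sum_{v\notin\sigma}t_v$ satisfies $Y\mu=\mu$ on the cone over each
simplex. If $y$ denotes smooth coordinates normal to the cone over~$\sigma$,
then $\sum_{v\notin\sigma}t_v\partial_vy=y+O(|y|^2)$, and
$\partial_vy=O(|y|)$ for $v\in\sigma$. So $Y$ also points out of a small ball
$\{|y|\leq\mathrm{const}\}$ in~$X_{\sigma}$. Outside this ball, a smooth
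approximation to $Y$ still increases $\mu$ at a definite rate, and its flow
identifies the complement of the ball with a collar.
\end{proof}

Using a compatible system of collars, attach the ends
$X_{\sigma}\times[0,\infty)^{\sigma}$ to~$X$. This gives a manifold $Z$ without
boundary, with coordinates $x_v\geq 0$ on the ends. Let $Z_{\sigma}$ be
obtained from $X_{\sigma}$ in the same way. Then the subset $\{x_v>0\}$ of
$Z_{\sigma}$ is $Z_{\sigma\cup v}\times(0,\infty)$, and likewise for
$Z_{\emptyset}:=Z$.

\subsection{Smoothing the cone}
The metric on each link will be deformed to the round one very slowly. This
device goes back to Gromov--Thurston~\cite{grth87} and
Farrell--Jones~\cite{fajo89}, and its inductive use over all strata is due to
Ontaneda~\cite{onta20}. We need the following Euclidean version.

\begin{lem}
\label{lem:cone}
After rescaling the $x_v$, there are a number $r>0$ and, for each
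$\sigma\in K$, a metric $g_{\sigma}$ and a proper function
$\rho_{\sigma}\geq 0$ on $Z_{\sigma}$ with the following properties.
\begin{itemize}
\item[(i)] On $\{x_v>r\}$ we have $g_{\sigma}=g_{\sigma\cup v}+\rmd x_v^2$ and
$\rho_{\sigma}^2=\rho_{\sigma\cup v}^2+x_v^2$.
\item[(ii)] The set $\{\rho_{\sigma}\leq 2\}$ is a Euclidean ball with radial
coordinate $\rho_{\sigma}$. Away from its centre, $\rho_{\sigma}$ is smooth
and $|\nabla\rho_{\sigma}|=1$.
\item[(iii)] With $u_{\sigma}:=\rho_{\sigma}^2/2$, the tensor
$\Hess u_{\sigma}-g_{\sigma}$ and the curvature tensor $\Rm$ of $g_{\sigma}$
have norm at most $1/8$ with respect to the metric
\[ q_{\sigma}:=g_{\sigma}-
\frac{\rho_{\sigma}^2}{1+\rho_{\sigma}^2}\,\rmd\rho_{\sigma}^2.\]
\end{itemize}
\end{lem}

\begin{proof}
We drop the index $\sigma$. First we arrange (i), condition (ii) for a ball of
some positive radius, the boundedness of $\Rm$ and
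$\Rm(\nabla u,\cdot,\cdot,\cdot)$, and
\begin{equation}
\label{eqn:delta}
|\Hess u-g|_g+|\Rm(\nabla u,\cdot,\cdot,\nabla u)|_g\leq\delta
\end{equation}
for a prescribed $\delta>0$. We argue by induction on $k=\dim Z_{\sigma}$,
starting with $\rho=0$ for $k=0$.

For $k\geq 1$, the formulae in (i) define $g$ and $\rho$ consistently outside a
compact set, and the bounds carry over from dimension $k-1$. Choose
$\chi\geq 0$ vanishing precisely on $(-\infty,r]$. The field
$\sum\chi(x_v)\partial_{x_v}$ increases $\rho$ and points out of
$\bigcap_v\{x_v\leq r+1\}\cong X_{\sigma}$. By Lemma~\ref{lem:dual}, a high
level set of $\rho$ therefore bounds a disc. So we may identify $Z_{\sigma}$
with $\R^k$ such that, outside a ball, $\rho$ is the radial coordinate and
\[ g=\rmd\rho^2+\rho^2h_s,\qquad s=\log\rho,\]
for a family of metrics $h_s$ on~$S^{k-1}$. With $B=\frac12h^{-1}\dot{h}$, the
two tensors in (\ref{eqn:delta}) correspond to the endomorphisms $B$ and
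$-(\dot{B}+B+B^2)$. Thus, for small $\delta$ and up to constants depending only
on $k$, inequality (\ref{eqn:delta}) says that
$|\dot{h}|_h+|\ddot{h}|_h\leq\delta$.

Reparametrise the family over an $s$-interval of length one so that it is
constant below that interval. This multiplies $\delta$ by a dimensional
constant. Further down, let $h_s$ move to the round metric over an interval so
long that the same bound holds. The new metric is Euclidean near the origin and
unchanged outside a compact set, so (i) holds with a larger~$r$. As there are
only $n$ steps, the final $\delta$ is as small as we like.

Now multiply $\rho$, $r$ and the $x_v$ by a large number $l$, and $g$ by~$l^2$.
This leaves (\ref{eqn:delta}) unchanged, and it divides the norms of $\Rm$ and
$\Rm(\nabla u,\cdot,\cdot,\cdot)$ by $l^2$ and~$l$, respectively. A
$q$-orthonormal frame consists of $\sqrt{1+\rho^2}\,\nabla\rho$ and
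$g$-orthonormal vectors tangent to the level set of~$\rho$. Since $\Hess u-g$
annihilates $\nabla\rho$, statement (iii) follows.
\end{proof}

For $\sigma=\emptyset$, the formulae in (i) define a metric $g$ and a function
$\rho$ on the union of the sets $\{x_v>r\}\subset Z$. As in the proof, for a
large number $\rho_0$ the gradient flow of $\rho$ gives a diffeomorphism
\[ U:=\{\rho>\rho_0\}\cong M\times(\rho_0,\infty).\]
For some $r'\geq r$, the manifold $U$ is covered by the open sets
\[ U_{\sigma}:=U\cap\bigl(\{\rho_{\sigma}<r'\}\times(r,\infty)^{\sigma}\bigr),
\qquad\sigma\in K.\]
Indeed, for a given point one may take $\sigma=\{v\co x_v>r\}$.

Call a function or a subset in $\R^d\times\R$ \emph{rotational} if it is
$W_d$-invariant and, for every set $I$ of coordinates of~$\R^d$, invariant
under the orthogonal group of $\R^I$ on $\{|x_I|<r'\}$. Such an object has a
\emph{transplant} to $U\times\R$: a point $(z,x_{\sigma},t)$ of
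$U_{\sigma}\times\R$ is made to correspond to
\[ (x_I,x_{\sigma},t)\in\R^I\times\R^{\sigma}\times\R=\R^d\times\R,
\qquad\text{where $|x_I|=\rho_{\sigma}(z)$}.\]
By (i), the result does not depend on~$\sigma$; by (ii), smoothness is
preserved.

\subsection{The model in Minkowski space}
\label{subsection:model}
Choose $\Lambda\geq 2r'+2$, and also large compared with~$\rho_0$. Write points
of $\R^{d,1}$ as $\zeta=(x,t)$, with $\langle\zeta,\zeta\rangle=|x|^2-t^2$. We
regard the polytope $\Omega$ from Theorem~\ref{thm:polytope} as a subset of the
hyperboloid $\HH^d$ by means of $x\mapsto(x,1)/\sqrt{1-|x|^2}$, but keep the
notation $c_f$ for the points in the Klein model. Property (ii) now says that
the normal of any facet meeting $\{|x_i|\leq\Lambda\}$ has vanishing
$i^{\mathrm{th}}$ component.

For a proper face $f$ of $\Omega$, set
\[ m_f:=\frac{(c_f,|c_f|^2)}{1-|c_f|^2},\qquad
\lambda_f:=\frac{|c_f|^2}{1-|c_f|^2}.\]
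If $f\subsetneq f'$, then $c_f\cdot c_{f'}=|c_{f'}|^2<|c_f|^2$. This has two
consequences. First, along any chain of faces the $\lambda_f$ are distinct, and
\begin{equation}
\label{eqn:gram}
\langle m_f,m_{f'}\rangle=\min\{\lambda_f,\lambda_{f'}\}.
\end{equation}
Secondly, $c_f\cdot(c_{f'}-c_f)<0$. By property (i), the vectors $c_{f'}-c_f$
with $\dim f'=\dim f+1$ (where $c_{\Omega}=0$) generate the cone of $\Omega$
transverse to~$f$. So $m_f$ lies in the relative interior of the normal cone
\[ \nu_f:=\bigl\{y\in f^{\perp}\co\langle y,p\rangle\leq 0
\text{ for all }p\in\Omega\bigr\}.\]
The $m_f$ thus define a barycentric subdivision of the normal cones.

Consider the concave function
\[ T(\zeta):=\min_{p\in\Omega}\bigl(-\langle\zeta,p\rangle\bigr).\]
If $T(\zeta)>0$ and the minimum is attained at~$p$, then $\zeta-T(\zeta)p$ lies
in the normal cone at~$p$. Conversely, this condition makes $p$ the unique
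minimiser. So on $\{T>0\}$ we have a unique, continuous decomposition
\begin{equation}
\label{eqn:decomp}
\zeta=Tp+y,\qquad y=\sum_f\alpha_fm_f,
\end{equation}
with coefficients $\alpha_f\geq 0$ supported on a chain of faces
containing~$p$. There $T$ is $C^1$ and piecewise smooth, with
$\rmd T=-\langle p,\cdot\,\rangle$. In particular, $\rmd T(m_f)=0$ on the open
set $\{\alpha_f>0\}$.

\begin{rem}
The level set $\{T=1\}$ consists of $\Omega$ and the Riemannian products
$f\times\nu_f$. Hypersurfaces of this kind are familiar as levels of the
cosmological time of flat spacetimes~\cite{bons05}. For convex spacelike
hypersurfaces as a source of non-positive curvature see~\cite{cdm97,doz99}.
\end{rem}

For $b>0$ we define
\[ \phi_{\zeta}(\lambda):=\sum_f\alpha_f\min\{\lambda,\lambda_f\},\qquad
\calP:=\bigl\{\zeta\co T(\zeta)>0,\ \phi_{\zeta}(\lambda)\leq b\sqrt{\lambda}
\text{ for all }\lambda>0\bigr\}.\]
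The part of $\calP$ where $1/2\leq T\leq 2$ is compact. The function
$\phi_{\zeta}$ is piecewise affine and eventually constant, whereas the square
root is strictly concave and increasing. So the inequality need only be checked
at the $\lambda_f$ with $\alpha_f>0$, and for $\zeta\in\calP$ it is strict at
all other $\lambda>0$. At these $\lambda_f$ we have
$\phi_{\zeta}(\lambda_f)=\langle\zeta,m_f\rangle$ by~(\ref{eqn:gram}). Set
\[ s_f(\zeta):=b-\langle\zeta,m_f\rangle/\sqrt{\lambda_f},\qquad
\calF_f:=\calP\cap\{\alpha_f>0,\ s_f=0\}.\]
By the continuity of the $\alpha_f$, near any of its points $\zeta$ the set
$\calP$ is given by the inequalities $s_f\geq 0$ for the faces $f$ with
$\zeta\in\calF_f$, and no other $\calF_f$ comes close to~$\zeta$. These faces
form a chain. In particular, the $\calF_f$ are closed in $\{T>0\}$, and they
are disjoint for distinct faces of equal dimension.

\begin{lem}
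\label{lem:rotational}
On $\{1/2\leq T\leq 2,\ |x_I|\leq r'+1\}$, the functions $T$ and $\alpha_f$ are
invariant under the orthogonal group of~$\R^I$, and the vectors $m_f$ with
$\alpha_f>0$ have vanishing $I$-components. Moreover,
\begin{equation}
\label{eqn:T0}
T^2=T_0^2-|x_I|^2,
\end{equation}
where $T_0(\zeta)$ is the value of $T$ at the point obtained from $\zeta$ by
setting $x_I=0$.
\end{lem}

\begin{proof}
Pairing $y$ in (\ref{eqn:decomp}) with the mirror image of $p$ in $\{x_i=0\}$,
we see that $y_ip_i\geq 0$. Hence $|p_I|\leq|x_I|/T\leq\Lambda$. So the normals
of all facets through $p$, and with them all $m_f$ with $p\in f$, have
vanishing $I$-components. For $\xi\in\R^I$ with $|\xi|\leq\Lambda$, let
$p^{\xi}\in\HH^d$ be the point with $I$-component $\xi$ whose other components
are proportional to those of~$p$. As $\xi$ varies, $p^{\xi}$ stays on, or on
the same side of, each hyperplane whose normal has vanishing $I$-component, and
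it cannot reach any other facet. Thus $p^{\xi}$ lies in $\Omega$, on the same
faces as~$p$. When we rotate $x_I$ or set it to zero, the decomposition
(\ref{eqn:decomp}) is therefore obtained by doing the same to $Tp$ and
keeping~$y$. This gives all the statements.
\end{proof}

Let $T_{\kappa}$ be the convolution of $T$ with a mollifier that is
rotationally symmetric in the Euclidean sense and supported in the ball of
small radius~$\kappa$. This is a smooth concave function. Its gradient is minus
an average of points of $\Omega$, and hence timelike. So
$S:=\{T_{\kappa}=1\}$ is a smooth spacelike hypersurface, the graph of an even
convex function on~$\R^d$.

For $\kappa$ small, $\rmd T_{\kappa}(m_f)=0$ near $S\cap\calF_f$. There the
constant unit vector $-m_f/\sqrt{\lambda_f}$ is tangent to~$S$, so it is
parallel on $S$ and equal to the gradient of~$s_f|_S$. For
$0<\lambda_1<\ldots<\lambda_k$, the matrix $(\min\{\lambda_i,\lambda_j\})$ is
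positive definite, and its inverse is tridiagonal with off-diagonal entries
$-1/(\lambda_{j+1}-\lambda_j)$. By~(\ref{eqn:gram}), we conclude that
$S\cap\calP$ is a manifold with the $n+1$ walls
\[ F_j:=\bigcup_{\dim f=j}S\cap\calF_f,\qquad j=0,\ldots,n,\]
and that its metric is polyhedral and obtuse.

\subsection{The transplanted hypersurface}
By Lemma~\ref{lem:rotational}, the set $S\cap\calP$ is rotational, and so are
$T_{\kappa}$ near $S$ and the defining functions of the walls. Let $P$ be the
transplant of $S\cap\calP$ to the Lorentzian manifold
$(U\times\R,\,g-\rmd t^2)$. On $U_{\sigma}\times\R$ the defining functions of
the walls are the same affine functions of $(x_{\sigma},t)$ as in the model.
So $P$ is spacelike, it has $n+1$ walls, and its metric is again polyhedral and
obtuse.

\begin{lem}
\label{lem:boundary}
The rounded boundary of $P$ is diffeomorphic to~$M$.
\end{lem}

\begin{proof}
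Every facet of $\Omega$ lies in $\{|x|>\Lambda\}$. So the walls lie in
$\{|x|>\Lambda/2\}$, and over $\{|x|\leq\Lambda/4\}$ the hypersurface $S$ is
close to $\HH^d$ and contained in~$\calP$. By convexity, $t|_S$ has positive
radial derivative for $|x|\geq 1$. Hence $t|_P$ increases along the gradient
lines of~$\rho$. It has no critical points, and its level set
$\{t=\rho_0+2\}$ is a copy of $M$ lying below the walls. Since
$\rmd t(m_f)=\lambda_f>0$, the gradient of $t|_P$ points outwards across each
wall. Its flow identifies that level set with the rounded boundary.
\end{proof}

\begin{lem}
\label{lem:curvature}
For $\kappa$ sufficiently small, $P$ has $\sec\leq 0$.
\end{lem}

\begin{proof}
We work on $U_{\sigma}\times\R$, and write $\rho,u,g,q$ for the data
on~$Z_{\sigma}$ and $w_I$ for the $Z_{\sigma}$-component of a vector~$w$. The
second fundamental form of $P$ is
$\II=-\Hess T_{\kappa}/|\rmd T_{\kappa}|$, and the Gau{\ss} equation for a
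spacelike hypersurface reads
\begin{equation}
\label{eqn:gauss}
\Rm^P(v,w,w,v)=\Rm(v_I,w_I,w_I,v_I)-\bigl(\II(v,v)\II(w,w)-\II(v,w)^2\bigr).
\end{equation}
Where $\rho<2$, the ambient space is locally the Minkowski model and
$\II\geq 0$, so there is nothing to prove. For $1\leq\rho<r'$ we are going to
show that
\begin{equation}
\label{eqn:II}
\II(w,w)\geq\tfrac12\,q(w_I,w_I)\qquad\text{for all $w\in TP$}.
\end{equation}
By Lemma~\ref{lem:cone}~(iii), the right-hand side of (\ref{eqn:gauss}) is then
at most $(\frac18-\frac14)|v_I\wedge w_I|_q^2$.

Consider the model first, with $\rho=|x_I|$, and let $w^{\perp}$ be the
component of $w_I$ orthogonal to~$x_I$. Differentiating (\ref{eqn:T0}) twice
and using the concavity of~$T_0$, we find that almost everywhere
\begin{eqnarray*}
-T\Hess T(w,w) & \geq & |w^{\perp}|^2+\rmd\rho(w)^2+\rmd T(w)^2-\rmd T_0(w)^2\\
 & = & |w^{\perp}|^2+\frac{\rho^2}{T^2+\rho^2}
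       \Bigl(\frac{T}{\rho}\,\rmd\rho(w)-\rmd T(w)\Bigr)^2.
\end{eqnarray*}
Let $w$ be tangent to $S$ at a given point. Divide by~$T$, and average over the
$\kappa$-ball about that point against the mollifier. On this ball, $T$, $\rho$
and $\rmd\rho$ are constant up to an error that tends to zero uniformly
with~$\kappa$. The average of $\rmd T(w)$ is $\rmd T_{\kappa}(w)=0$. Jensen's
inequality therefore gives
\[ -\Hess T_{\kappa}(w,w)\geq
|w^{\perp}|^2+\frac{\rmd\rho(w)^2}{1+\rho^2}-o(1)\,|w_I|^2
\geq\bigl(1-o(1)\bigr)\,q(w_I,w_I).\]

Now identify the tangent space of $Z_{\sigma}$ with $\R^I$ by an isometry
matching the gradients of~$\rho$. The differential of $T_{\kappa}$ is the same
as in the model, and its Hessian changes by
\[ \frac{1}{\rho}\,\frac{\partial T_{\kappa}}{\partial\rho}\,(\Hess u-g).\]
For $\kappa\rightarrow 0$, the coefficient tends to $-1$ by~(\ref{eqn:T0}), and
$|\rmd T_{\kappa}|$ tends to~$1$, both uniformly on~$P$. With
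Lemma~\ref{lem:cone}~(iii) we obtain
$\II(w,w)\geq(\frac78-o(1))\,q(w_I,w_I)$, which implies~(\ref{eqn:II}).
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main} -- Non-positive curvature}
The choices have been made in the following order: the data of
Lemma~\ref{lem:cone}, then $\Lambda$ and $\Omega$, then $b$, and
finally~$\kappa$. By Lemmas~\ref{lem:boundary} and~\ref{lem:curvature},
Proposition~\ref{prop:corners} yields a normal crossing cover of $M$ with group
$(\Z/2)^n$ and an invariant metric with $\sec\leq 0$. Since $M$ is connected,
the group permutes the components of the cover transitively. Take $N$ to be one
of them, and $G$ its stabiliser. This proves the theorem up to statement~(b).

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{The hyperbolic part}
\label{section:volume}
We now show that, for suitable parameters, almost all of the volume of $N/G$
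comes from the facets of~$\Omega$.

\subsection{The volume near the coordinate hyperplanes}
The set $\partial\Omega\subset\HH^d$ is rotational by the proof of
Lemma~\ref{lem:rotational}. Let $Y\subset U\times\R$ be its transplant, and
$Y_0$ the part of $Y$ over the sets $U_{\sigma}$ with $|\sigma|=d$. Thus $Y_0$
consists of one isometric copy of
$\partial\Omega\cap\{x_1,\ldots,x_d>r\}$ for each $n$-simplex of~$K$.

\begin{lem}
\label{lem:volume}
We have $\vol(Y_0)/\vol(Y)\rightarrow 1$ for $\Lambda\rightarrow\infty$.
\end{lem}

\begin{proof}
The set $\partial\Omega\cap\{|x_i|\leq\Lambda\}$ is a union of geodesic
segments orthogonal to the hyperplane $\{x_i=0\}$, each extending a distance
$\arsinh\Lambda$ to either side. The volume element increases with the distance
from the hyperplane. With $V:=\vol(\partial\Omega)$, this gives
\[ \vol\bigl(\partial\Omega\cap\{|x_i|\leq r'\}\bigr)\leq\theta V,\qquad
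\theta:=\frac{\arsinh r'}{\arsinh\Lambda}.\]
Hence $\vol(Y_0)\geq 2^{-d}(1-d\theta)V$. Over $U_{\sigma}$ with $|\sigma|<d$,
transplanting replaces the spheres $\{|x_I|=\rho\}$, $\rho<r'$, by the level
sets $\{\rho_{\sigma}=\rho\}$, and it does not affect the metric orthogonal to
them. This changes volumes by a factor bounded independently of~$\Lambda$. So
$\vol(Y\setminus Y_0)=O(\theta)V$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main} -- The volume estimate}
Fix $\Lambda$ such that $\vol(Y_0)>(1-\varepsilon)\vol(Y)$. Choose open sets
$O\Subset O'\Subset Y_0$, with closures in the interiors of the facets, such
that still $\vol(O)>(1-\varepsilon)\vol(Y)$. On $O'$ the metric is hyperbolic.

The boundary of $\{T=1\}\cap\calP$ is the union, over the proper faces $f$, of
the product of $f$ with a polyhedron in $\nu_f$ of dimension $n-\dim f$ that
scales linearly with~$b$. For a facet, this piece is the translate of $f$ by
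$bm_f/\sqrt{\lambda_f}$. The remaining pieces and their transplants have
volume~$O(b)$. As $\kappa\rightarrow 0$, the walls of $P$ converge in the
$C^1$-topology to those of the transplant of $\{T=1\}\cap\calP$. So
$\vol(\partial P)$ is as close to $\vol(Y)$ as we wish if first $b$ and then
$\kappa$ is chosen small.

Near the translate of the closure of~$O'$, the function $T$ is smooth, so there
the convergence is in the $C^{\infty}$-topology. By Remark~\ref{rem:small}, the
unbranched part of $N/G$ then contains a copy of $O'$ whose metric is
arbitrarily $C^2$-close to the hyperbolic one, and $\vol(N/G)$ is arbitrarily
close to $\vol(Y)$. Using a cut-off function chosen before~$\kappa$, with
support in $O'$ and equal to $1$ on~$O$, we interpolate between the two
metrics. The curvature stays negative on $O'$ and becomes $-1$ on~$O$. The lift
of this metric to $N$ satisfies (a) and~(b), and the proof of
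Theorem~\ref{thm:main} is complete.\qed

\end{document}
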